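\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1.0in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{prob}[theorem]{Problem}

\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{claim}{Claim}

\newcommand{\fr}{Fra\"iss\'e }
\renewcommand{\phi}{\varphi}
\newcommand{\emb}[1]{\mathrm{Emb}(#1)}
\newcommand{\aut}[1]{\mathrm{Aut}(#1)}
\newcommand{\Min}{\mathrm{Min}}
\newcommand{\ecl}{=_{\mathrm{cl}}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cc}{\mathfrak{c}}

\begin{document}
\title{A Dichotomy for the Minimal Flows of a Polish Group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Zucker showed that the automorphism group of a \fr structure has metrizable universal minimal flow exactly when its age has finite Ramsey degrees. We strengthen this theorem, and its extension to Polish groups, to a dichotomy for the whole class of minimal flows. A Polish group has metrizable universal minimal flow iff a single metrizable flow maps onto all of its metrizable minimal flows, iff these flows can be classified by real numbers, iff they can be classified by countable structures. In the non-metrizable case, we determine the least possible complexity of the classification problem.
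\end{abstract}

\section{Introduction}

Let $G$ be a Polish group. A \emph{$G$-flow} is a compact Hausdorff space with a continuous action of $G$, and a flow is \emph{minimal} if all of its orbits are dense. A flow $Y$ is a \emph{factor} of $X$ if there is a continuous equivariant map, or \emph{$G$-map}, from $X$ onto $Y$. Up to isomorphism, exactly one minimal flow has every minimal flow as a factor. This is the \emph{universal minimal flow} $M(G)$.

Kechris, Pestov and Todor\v{c}evi\'c [KPT] and Nguyen Van Th\'e [NVT] used structural Ramsey theory to compute $M(G)$ for many closed subgroups of $S_\infty$. The flows they obtain are metrizable, and Zucker proved that their method accounts for every metrizable example.

\begin{theorem}[{[Z1]}]
Let $\mathbf{K}$ be a \fr structure with age $\mathcal{K}$, and let $G=\aut{\mathbf{K}}$. Then $M(G)$ is metrizable iff every $\mathbf{A}\in\mathcal{K}$ has finite Ramsey degree, iff $M(G)$ is the orbit closure of a \fr expansion of $\mathbf{K}$ by countably many relations.
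\end{theorem}

Melleray, Nguyen Van Th\'e and Tsankov [MNT] and Ben Yaacov, Melleray and Tsankov [BMT] extended this description to all Polish groups: $M(G)$ is metrizable iff $G$ has a closed, co-precompact, extremely amenable subgroup. Further characterizations can be found in [Z2], [BZ1] and [BZ2]; for instance, $M(G)$ is metrizable iff the almost periodic points of every $G$-flow form a closed set.

When $M(G)$ is metrizable, the minimal flows of $G$ form a simple class. There is a largest one, and by [MNT] and [BMT] they can be classified by real numbers. This paper is about the converse. A non-metrizable $M(G)$ is an inverse limit of metrizable minimal flows, and it is conceivable that these flows fall into only a few isomorphism types, each of which occurs as a factor of $M(G)$ in uncountably many ways. We show that this never happens.

To state the result, write $\cong_G$ for isomorphism on the standard Borel space of metrizable minimal $G$-flows (see section 2). Recall that an equivalence relation $R$ is \emph{Borel reducible} to $R'$ if there is a Borel map $\rho$ with $x\mathrel{R}y\Leftrightarrow\rho(x)\mathrel{R'}\rho(y)$. It is \emph{smooth} if it is Borel reducible to equality on $\mathbb{R}$, and \emph{classifiable by countable structures} if it is Borel reducible to isomorphism of countable structures in a countable language. Set $\cc=2^{\aleph_0}$ and $Q=[0,1]^{\N}$, and let $\|\cdot\|$ be the supremum norm. For sequences $s,t\in Q^{\N}$, put
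$$s\ecl t\iff \{s_k:k\in\N\}\text{ and }\{t_k:k\in\N\}\text{ have the same norm closure}.$$
Our main theorem is the following.

\begin{theorem}\label{main}
For a Polish group $G$, the following are equivalent:
\begin{enumerate}
\item $M(G)$ is metrizable,
\item Some metrizable $G$-flow has every metrizable minimal $G$-flow as a factor,
\item $\cong_G$ is smooth,
\item $\cong_G$ is classifiable by countable structures,
\item $\ecl$ is not Borel reducible to $\cong_G$,
\item $G$ has fewer than $2^{\cc}$ minimal flows up to isomorphism.
\end{enumerate}
If $G=\aut{\mathbf{K}}$ for a \fr structure $\mathbf{K}$ with age $\mathcal{K}$, these are also equivalent to:
\begin{enumerate}
\setcounter{enumi}{6}
\item Every $\mathbf{A}\in\mathcal{K}$ has finite Ramsey degree,
\item For every $\mathbf{A}\in\mathcal{K}$, the flow of $2$-colorings of $\emb{\mathbf{A},\mathbf{K}}$ has fewer than $\cc$ minimal subflows.
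\end{enumerate}
\end{theorem}

The new content is that each of (2)--(6) and (8) implies (1). Thus $\cong_G$ is either smooth or at least as complicated as $\ecl$. This gap is the largest possible.

\begin{theorem}\label{sharp}
There is a closed subgroup $G$ of $S_\infty$ such that $\cong_G$ and $\ecl$ are Borel reducible to each other.
\end{theorem}

We know of earlier results of this kind only for particular groups. Geschke [Ge] showed that (2) fails for every countably infinite discrete group. For $G=\mathbb{Z}$, Li and Peng [LP] showed that (4) fails, and the recent preprint [Min] shows that $\cong_{\mathbb{Z}}$ has the largest complexity of any orbit equivalence relation, which for this one group is more than we prove. Theorem \ref{main} applies, for example, to every non-compact locally compact Polish group (see [KPT]) and to the homeomorphism group of every closed manifold of dimension at least $2$ (see [GTZ]). For general Polish groups, the closest result is the reflection theorem of Zucker [Z3]: if $M(G)$ has no comeager orbit, then some metrizable minimal flow has none. That theorem does not detect metrizability, since Kwiatkowska [Kw] found groups for which $M(G)$ is non-metrizable and has a comeager orbit.

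The proof rests on a simple invariant. If $F\subseteq G$ is finite and $f$ is a continuous real function on a flow, the number $\min_x\max_{g\in F}f(xg)$ does not change when $f$ is pulled back along a factor map. When $M(G)$ is not metrizable, we find finite sets $F_0,F_1,\dots$ for which these numbers can be prescribed independently of one another.

Section 2 contains preliminaries. In section 3 we construct the sets $F_n$, and in section 4 we use them to embed the norm-closed subsets of $Q$ into the minimal flows of $G$. Section 5 gives the matching upper bounds. Section 6 treats Ramsey degrees, one structure at a time, and completes the proof of Theorem \ref{main}.

\section{Preliminaries}

We fix a Polish group $G$, a countable dense subgroup $G_0$, and a compatible left-invariant metric $d$. Write $|g|=d(1_G,g)$ and $B_r=\{g:|g|<r\}$. A \emph{neighborhood} is always a symmetric open neighborhood of $1_G$, and $E,F$ always denote non-empty finite subsets of $G$. Actions are on the right, and $\N=\{0,1,\dots\}$.

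\subsection{The Universal Minimal Flow}

Write $M=M(G)$, and let $\Gamma$ be the group of automorphisms of the flow $M$. We use the classical fact that every $G$-map $M\to M$ belongs to $\Gamma$ (see [Z1], Proposition 2.4). We write $C(X)$ for the algebra of continuous real functions on $X$. Each closed, $G$-invariant, unital subalgebra of $C(M)$ determines a factor of $M$, which is metrizable iff the subalgebra is separable, and every minimal flow arises in this way. Since the translate $x\mapsto f(xg)$ depends continuously on $g$ in norm, countably many functions always generate a metrizable factor.

\begin{lemma}\label{graph}
If $Y$ is a $G$-flow, then every subflow of $M\times Y$ contains the graph of a $G$-map $M\to Y$.
\end{lemma}

\begin{proof}
There is a $G$-map $(\alpha,\beta)$ from $M$ into the given subflow. Then $\alpha\in\Gamma$, and the image is the graph of $\beta\circ\alpha^{-1}$.
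\end{proof}

Call a function $\phi:M\to[0,1]$, continuous or not, \emph{$k$-Lipschitz} if $|\phi(xg)-\phi(x)|\leq k|g|$ for all $x$ and $g$. The next lemma is a form of the known fact that $M$ is maximally highly proximal (see [AG] and [Z3]).

\begin{lemma}\label{reg}
If $\phi:M\to[0,1]$ is $k$-Lipschitz, there is a continuous $k$-Lipschitz $f:M\to[0,1]$ which agrees with $\phi$ at every point of continuity of $\phi$.
\end{lemma}

\begin{proof}
Let $Y$ be the space of $k$-Lipschitz functions $(G,d)\to[0,1]$ under pointwise convergence. It is a $G$-flow under $(u\cdot g)(h)=u(gh)$. The map sending $x\in M$ to the function $h\mapsto\phi(xh)$ is equivariant, so the closure of its graph is a subflow of $M\times Y$. This subflow contains the graph of a $G$-map $\beta$. Set $f(x)=\beta(x)(1_G)$. As $f(xg)=\beta(x)(g)$, the function $f$ is $k$-Lipschitz. For each $x$ there is a net $x_i\to x$ with $\phi(x_i)\to f(x)$, which gives the last assertion.
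\end{proof}

\begin{cor}\label{bump}
If $W\subseteq M$ is non-empty and open and $r>0$, there is a continuous $(1/r)$-Lipschitz $\psi:M\to[0,1]$ which is $1$ on $W$ and $0$ outside $\overline{WB_r}$.
\end{cor}

\begin{proof}
Apply Lemma \ref{reg} to $\phi(x)=\max\bigl(0,\,1-\frac1r\inf\{|g|:xg\in W\}\bigr)$.
\end{proof}

\subsection{The Space of Metrizable Minimal Flows}

Let $G_0$ act on the Hilbert cube $\mathbb{H}=[0,1]^{\N\times G_0}$ by $(\xi\cdot g)(k,h)=\xi(k,gh)$. Let $\Min(G)$ be the set of minimal $G_0$-subflows $X\subseteq\mathbb{H}$ such that for each $k$,
$$\max_{\xi\in X}|\xi(k,g)-\xi(k,1_G)|\to0\quad\text{as }g\to1_G\text{ in }G_0.$$
This is a Borel subset of the Vietoris space of $\mathbb{H}$. Indeed, invariance is a closed condition, the displayed maxima depend continuously on $X$, and minimality says that each basic open set either misses $X$ or has $G_0$-translates which cover $X$.

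If $X\in\Min(G)$, the action gives a continuous homomorphism from $G_0$ to the Polish group $\mathrm{Homeo}(X)$. This extends uniquely to $G$, making $X$ a minimal $G$-flow. Conversely, if $X$ is a metrizable minimal $G$-flow and the continuous functions $u_k:X\to[0,1]$ separate points, then $x\mapsto(u_k(xh))_{k,h}$ is an isomorphism onto a member of $\Min(G)$. We regard $\cong_G$ as a relation on $\Min(G)$.

The set $Q$ carries both the product topology and the norm. Its Borel structure always comes from the product topology.

\begin{prop}\label{turb}
The relation $\ecl$ is not classifiable by countable structures.
\end{prop}

\begin{proof}
By Hjorth's theory of turbulence [Hj], the relation $x-y\in c_0$ on $\mathbb{R}^{\N}$ is not classifiable by countable structures. We reduce it to $\ecl$. Give $\mathbb{R}^{\N}$ the complete metric $\min(1,\|x-y\|)$, and embed it isometrically in $[0,1]^{\N\times\mathbb{Q}}\cong Q$ by $e(x)(n,q)=\min(1,|x(n)-q|)$. Let $(y_k)$ list the finitely supported rational sequences, and send $x$ to $(e(x+y_k))_k$. This map is Borel, and the norm closure of $\{e(x+y_k):k\in\N\}$ is $e(x+c_0)$.
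\end{proof}

\section{Independent Syndetic Sets}

Call $A\subseteq M$ \emph{$F$-syndetic} if $xF$ meets $A$ for every $x\in M$, and \emph{$F$-thick} if $xF\subseteq A$ for some $x\in M$. So $A$ is $F$-thick iff $M\setminus A$ is not $F$-syndetic. Both notions are preserved by $\Gamma$. By minimality, each non-empty open set is $F$-syndetic for some $F$.

Either notion can be used to compare the sizes of two sets. Our construction depends on the fact that the two comparisons agree.

\begin{prop}\label{dual}
Let $A\subseteq M$ be open and $D\subseteq M$ closed. The following are equivalent:
\begin{enumerate}
\item $\gamma(A)\subseteq D$ for some $\gamma\in\Gamma$,
\item For every $F$, if $A$ is $F$-syndetic, then so is $D$,
\item For every $F$, if $A$ is $F$-thick, then so is $D$.
\end{enumerate}
\end{prop}

\begin{proof}
Clearly (1) implies (2) and (3).

$(2\Rightarrow1)$ Fix $y\in M$, and set $R=\{g\in G:yg\notin D\}$. If $F\subseteq R$, then $D$ is not $F$-syndetic, so neither is $A$. Hence the closed sets $\{z:zg\notin A\}$, for $g\in R$, have the finite intersection property. Pick $z$ lying in all of them. For every $g\in G$, we now have that $zg\in A$ implies $yg\in D$. So the closed set $\{(x,x'):x\notin A\text{ or }x'\in D\}$ contains the orbit closure of $(z,y)$. By Lemma \ref{graph} it contains the graph of some $\gamma\in\Gamma$, and $\gamma(A)\subseteq D$.

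$(3\Rightarrow1)$ Condition (3) is condition (2) for the open set $M\setminus D$ and the closed set $M\setminus A$. So $\gamma(M\setminus D)\subseteq M\setminus A$ for some $\gamma\in\Gamma$, and then $\gamma^{-1}(A)\subseteq D$.
\end{proof}

Write $A\preceq D$ when these conditions hold. We call a closed set $D$ \emph{light} if $M\setminus D\not\preceq D$.

Given a neighborhood $V$ and a set $F$, let $O(V,F)$ be the largest open set $U\subseteq M$ such that $\overline{WV}$ is $F$-syndetic for every non-empty open $W\subseteq U$. This exists because the property is preserved by unions. It is $\Gamma$-invariant and increases with $F$. Put $O(V)=\bigcup_FO(V,F)$, and consider the following condition:
\begin{equation}\tag{$*$}
\text{For every neighborhood $V$, there is $F$ with $O(V,F)=M$.}
\end{equation}
This is a variant of the metrizability criteria in [BMT] and [Z2]. The compactness of $\Gamma$ in the next proposition goes back to [MNT].

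\begin{prop}\label{star}
If $(*)$ holds, then $M$ is metrizable, and $\Gamma$ is compact in the topology of uniform convergence.
\end{prop}

\begin{proof}
Let $\mathcal{H}\subseteq C(M)$ be a bounded set such that for each $\epsilon>0$, there is a neighborhood $V$ with $|f(xv)-f(x)|\leq\epsilon$ for all $f\in\mathcal{H}$, $x\in M$ and $v\in V$. We first show that $\mathcal{H}$ is totally bounded. Fix $\epsilon$, a corresponding $V$, a set $F$ with $O(V,F)=M$, and a point $x\in M$. Suppose $f,f'\in\mathcal{H}$ and $\|f-f'\|>3\epsilon$. Then $W=\{|f-f'|>3\epsilon\}$ is non-empty and open, and $|f-f'|\geq\epsilon$ on $\overline{WV}$. So $f$ and $f'$ differ by at least $\epsilon$ somewhere on the finite set $xF$. It follows that any subset of $\mathcal{H}$ with mutual distances greater than $3\epsilon$ is finite.

For each $k$, this applies to the set of continuous $k$-Lipschitz functions. By Corollary \ref{bump} and joint continuity of the action, the continuous Lipschitz functions separate points. Hence countably many of them do, and $M$ is metrizable. It also applies to $\{f\circ\gamma:\gamma\in\Gamma\}$ for any $f\in C(M)$, so $\Gamma$ is equicontinuous. A uniform limit of $G$-maps is a $G$-map, so $\Gamma$ is compact by the Arzel\`a--Ascoli theorem.
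\end{proof}

If $(*)$ fails, we can keep enlarging a light set, in any location we like, while keeping it light.

\begin{lemma}\label{light}
Suppose $(*)$ fails. Then there are a neighborhood $V$ and a family $\mathcal{D}$ of light sets, with $\emptyset\in\mathcal{D}$, such that for each $D\in\mathcal{D}$ and each non-empty open $U\subseteq M$, there is a non-empty open $W\subseteq U$ with $D\cup\overline{WV}\in\mathcal{D}$.
\end{lemma}

\begin{proof}
Fix a neighborhood $V_0$ with $O(V_0,F)\neq M$ for all $F$, and a neighborhood $V_1$ with $V_1^2\subseteq V_0$.
\vspace{2mm}

\emph{Case 1: $O(V_1)$ is dense.} Set $V=V_1$ and $D_F=\overline{O(V,F)V}$. Let $\mathcal{D}$ consist of the closed sets contained in some $D_F$. Given $D\subseteq D_F$ and $U$, choose $F'\supseteq F$ so that $W=U\cap O(V,F')$ is non-empty. Then $D\cup\overline{WV}\subseteq D_{F'}$.

It remains to check lightness. Suppose $D_F=M$. Then for each non-empty open $W$, the open set $W'=WV\cap O(V,F)$ is non-empty, so $\overline{WV_0}\supseteq\overline{W'V}$ is $F$-syndetic. This contradicts the choice of $V_0$. Hence each $D_F$ is a proper $\Gamma$-invariant subset of $M$. No automorphism sends a point outside $D_F$ into $D_F$, so all closed subsets of $D_F$ are light.
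\vspace{2mm}

\emph{Case 2: Some non-empty open set $Z$ misses $O(V_1)$.} Write $M=Zg_1\cup\dots\cup Zg_k$, and set $V=\bigcap_ig_i^{-1}V_1g_i$. We check that $O(V)=\emptyset$. If not, there are $i$, $F$ and a non-empty open $U\subseteq Z$ with $Ug_i\subseteq O(V,F)$. For each non-empty open $W\subseteq U$, the set $\overline{WV_1}g_i\supseteq\overline{Wg_iV}$ is $F$-syndetic. So $U\subseteq O(V_1,Fg_i^{-1})$, a contradiction.

\begin{claim}
If $A$ is open and $E$-thick and $U$ is non-empty and open, then there is a non-empty open $W\subseteq U$ such that $A\setminus\overline{WV}$ is $E$-thick.

Indeed, the non-empty open set $\{x:xE\subseteq A\}$ is $F$-syndetic for some $F$. As $U\not\subseteq O(V,FE)$, there are a non-empty open $W\subseteq U$ and a point $x$ such that $xFE$ misses $\overline{WV}$. For some $g\in F$ we have $xgE\subseteq A$, and the claim follows.
\end{claim}

Let $\mathcal{D}$ be the family of all light sets, and let $D\in\mathcal{D}$ and $U$ be given. By Proposition \ref{dual}(3), there is $E$ such that $M\setminus D$ is $E$-thick and $D$ is not. By the claim, there is a non-empty open $W_1\subseteq U$ such that $A=M\setminus(D\cup\overline{W_1V})$ is $E$-thick. Therefore $A\not\preceq D$.

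Now we switch to Proposition \ref{dual}(2), which gives $F$ such that $A$ is $F$-syndetic and $D$ is not. Then $M\setminus D$ is $F$-thick. A second use of the claim gives a non-empty open $W\subseteq W_1$ such that $D'=D\cup\overline{WV}$ is not $F$-syndetic. On the other hand, $M\setminus D'$ contains $A$, so is $F$-syndetic. Hence $D'$ is light.
\end{proof}

\begin{prop}\label{sets}
Suppose $(*)$ fails. Then there are a neighborhood $V$, non-empty open sets $W_n,U_n\subseteq M$, and finite sets $F_n\subseteq G$ such that each $W_n$ is $F_n$-syndetic, and $W_mV$ misses $W_n\cup U_nF_n$ whenever $m\neq n$.
\end{prop}

\begin{proof}
Let $V$ and $\mathcal{D}$ be as in Lemma \ref{light}. Given $D\in\mathcal{D}$, a non-empty open $U$, and $E$, we can apply the lemma to $Ug$ for each $g\in E$ in turn, shrinking $U$ each time. We end with a non-empty open $U'\subseteq U$ such that $D\cup U'EV$ is contained in a member of $\mathcal{D}$.

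We build the required sets together with an increasing sequence $D_n\in\mathcal{D}$, starting from $D_0=\emptyset$. Suppose $D_n$ is given. As it is light, there are $E$ and a non-empty open $U$ such that $UE$ misses $D_n$ and $D_n$ is not $E$-thick. Shrink $U$ so that $D_n\cup UEV\subseteq D'$ for some $D'\in\mathcal{D}$, and set $W_n=UE$. This open set is $E$-thick, so $W_n\not\preceq D_n$. By Proposition \ref{dual}(2), there are $F_n$ and a non-empty open $U_n$ such that $W_n$ is $F_n$-syndetic and $U_nF_n$ misses $D_n$. Shrink $U_n$ so that $D'\cup U_nF_nV\subseteq D_{n+1}$ for some $D_{n+1}\in\mathcal{D}$.

If $m<n$, then $W_mV\subseteq D_n$, which misses $W_n\cup U_nF_n$. If $m>n$, then $(W_n\cup U_nF_n)V\subseteq D_m$, which misses $W_m$. As $V$ is symmetric, we are done.
\end{proof}

Given these sets $F_n$ and any $G$-flow $X$, define $\mu:C(X)\to\ell^\infty$ by
$$\mu(f)(n)=\min_{x\in X}\,\max_{g\in F_n}f(xg),$$
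and set $I(X)=\mu(C(X))$. We have $\|\mu(f)-\mu(f')\|\leq\|f-f'\|$. If $\pi:X\to Y$ is a surjective $G$-map, then $\mu(f\circ\pi)=\mu(f)$. So $I(Y)\subseteq I(X)$ whenever $Y$ is a factor of $X$.

\begin{theorem}\label{key}
Suppose $(*)$ fails. Then there are continuous functions $f_a:M\to[0,1]$, for $a\in Q$, and a point $x_0\in M$ such that:
\begin{enumerate}
\item $\mu(f_a)=a$,
\item $\|f_a-f_b\|=\|a-b\|$,
\item For each $g\in G$, the map $a\mapsto f_a(x_0g)$ is continuous in the product topology.
\end{enumerate}
\end{theorem}

\begin{proof}
In the notation of Proposition \ref{sets}, choose $r>0$ with $B_r^2\subseteq V$, so that the open sets $W_nB_r$ are pairwise disjoint. Let $\psi_n$ be given by Corollary \ref{bump} for $W_n$ and $r$, and set $S_n=\{\psi_n>0\}$. These are open sets with $S_n\subseteq\overline{W_nB_r}$, so they too are pairwise disjoint. Put $S=\bigcup_nS_n$ and $\Omega=S\cup(M\setminus\overline{S})$, a dense open set.

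For $a\in Q$, the function $\sum_na(n)\psi_n=\sup_na(n)\psi_n$ is $(1/r)$-Lipschitz, and it is continuous at each point of $\Omega$. By Lemma \ref{reg}, it agrees on $\Omega$ with a continuous $(1/r)$-Lipschitz function $f_a$.

We have $f_a=a(n)$ on the $F_n$-syndetic set $W_n$, so $\mu(f_a)(n)\geq a(n)$. The open set $U_nF_n$ misses $S_m$ for all $m\neq n$. Hence $f_a\leq a(n)$ on $U_nF_n\cap\Omega$, and so on all of $U_nF_n$. This gives $\mu(f_a)(n)\leq a(n)$, proving (1). In (2), the inequality $\leq$ holds because $\Omega$ is dense, and $\geq$ follows from (1).

By the Baire category theorem, there is $x_0$ with $x_0G_0\subseteq\Omega$. For $g\in G_0$, the number $f_a(x_0g)$ is a fixed multiple of a fixed coordinate of $a$, so (3) holds. As all the $f_a$ are $(1/r)$-Lipschitz, (3) follows for general $g$ by taking uniform limits.
\end{proof}

\begin{cor}\label{weight}
$M$ is metrizable iff $(*)$ holds. If $M$ is not metrizable, then any $G$-flow which has every metrizable minimal flow as a factor has weight at least $\cc$.
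\end{cor}

\begin{proof}
If $(*)$ fails, then $C(M)$ is not separable by Theorem \ref{key}(2). With Proposition \ref{star}, this gives the first statement. For the second, each $f_a$ generates a metrizable factor $Y_a$ of $M$, and $a\in I(Y_a)$. If every $Y_a$ is a factor of $X$, then $\{0,1\}^{\N}\subseteq I(X)$. So $C(X)$ contains $\cc$ functions at mutual distance at least $1$.
\end{proof}

\section{The Non-metrizable Case}

Throughout this section $M$ is not metrizable, and we keep the notation of Theorem \ref{key}. Our goal is the following.

\begin{theorem}\label{embed}
One can assign to each non-empty norm-closed $C\subseteq Q$ a minimal flow $X_C$, which is metrizable when $C$ is norm-separable, so that $X_{C'}$ is a factor of $X_C$ iff $C'\subseteq C$. Moreover, this assignment induces a Borel reduction of $\ecl$ to $\cong_G$.
\end{theorem}

We would like $X_C$ to be generated by the functions $f_a$ with $a\in C$. However, algebraic combinations of their translates may produce unwanted values of $\mu$. We prevent this by first moving $Q$ into general position. The following lemma is a Lipschitz analogue of Mycielski's theorem on independent sets [My].

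\begin{lemma}\label{free}
For $j\in\N$, let $k_j\geq1$, and let $\Phi_j:Q^{k_j}\to\ell^\infty$ be Lipschitz for the supremum norms, with each coordinate upper semicontinuous in the product topology. Then there is $\theta:Q\to Q$, continuous in the product topology and $1$-Lipschitz in norm, such that
$$\bigl\|\theta(a_0)-\Phi_j(\theta(a_1),\dots,\theta(a_{k_j}))\bigr\|\geq\frac12\min_{1\leq i\leq k_j}\|a_0-a_i\|$$
for all $j$ and all $a_0,\dots,a_{k_j}\in Q$.
\end{lemma}

\begin{proof}
For $N\geq1$, write $\|a\|_N=\max_{m<N}|a(m)|$. Let $Q_N$ be the finite set of those $p\in Q$ which take values in $\{0,1/N,\dots,1\}$ and vanish on all coordinates $m\geq N$. We define the coordinates $\theta_0,\theta_1,\dots$ of $\theta$ in order. At stage $N$, we take one step for each pair $(j,p)$ with $j\leq N$ and $p=(p_0,\dots,p_{k_j})\in Q_N^{k_j+1}$. Each step defines at least one and at most finitely many new coordinates. All coordinates defined by the end of stage $N$ will be $1$-Lipschitz for $\|\cdot\|_N$, so $\theta$ will have both continuity properties.

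Consider the step for $(j,p)$, and suppose $\theta_m$ has been defined exactly for $m<n$. Write $k=k_j$, let the indices $i,l$ range over $\{1,\dots,k\}$, and set $\delta=\min_i\|p_0-p_i\|$. Call $b=(b_1,\dots,b_k)\in Q^k$ \emph{admissible} if for all $i,l$,
$$b_i(m)=\theta_m(p_i)\ \text{ for }m<n,\qquad b_i(n)=0,\qquad\|b_i-b_l\|\leq\|p_i-p_l\|.$$
There are two cases.
\begin{itemize}
\item If $\Phi_j(b)(n)\geq\delta/2$ for every admissible $b$, set $\theta_n=0$ and $n'=n$.
\item Otherwise, fix an admissible $b$ with $\Phi_j(b)(n)<\delta/2$. By upper semicontinuity, there is $n'\geq n$ such that this inequality persists for every tuple agreeing with $b$ on all coordinates $m\leq n'$. Set
\begin{align*}
\theta_n(a)&=\max\bigl(0,\,\delta-\|a-p_0\|_N\bigr),\\
\theta_m(a)&=\min\bigl(1,\,\min_l\,(b_l(m)+\|a-p_l\|_N)\bigr)\quad\text{for }n<m\leq n'.
\end{align*}
As $b$ is admissible, we have $\theta_m(p_i)=b_i(m)$ for all $i$ and all $m\leq n'$.
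\end{itemize}
In the first case $\theta_n(p_0)=0$, and in the second $\theta_n(p_0)=\delta$. So in both cases, every admissible $c$ with $c_i(m)=\theta_m(p_i)$ for all $i$ and all $m\leq n'$ satisfies
\begin{equation}\tag{$\dagger$}
|\theta_n(p_0)-\Phi_j(c)(n)|\geq\delta/2.
\end{equation}
This completes the construction.

Now fix $j$ and $a_0,\dots,a_k\in Q$, where $k=k_j$. For each large $N$, choose $p_0,\dots,p_k\in Q_N$ which are within $1/N$ of $a_0,\dots,a_k$ respectively in $\|\cdot\|_N$, and set
$$\eta_N=\frac1N+\max_{0\leq u,v\leq k}\bigl|\,\|a_u-a_v\|-\|p_u-p_v\|\,\bigr|.$$
Then $\eta_N\to0$. Let $n$, $n'$ and $\delta$ come from the step for $(j,p)$ at stage $N$, and define $c\in Q^k$ by
$$c_i(m)=\begin{cases}\theta_m(p_i)&\text{if }m\leq n',\\ \min_l\,(\theta_m(a_l)+\|p_i-p_l\|)&\text{if }m>n'.\end{cases}$$
By the triangle inequality $c$ is admissible, so $(\dagger)$ holds. For $m\leq n'$ we have $|c_i(m)-\theta_m(a_i)|\leq1/N$. For $m>n'$ we have $\theta_m(a_i)-\eta_N\leq c_i(m)\leq\theta_m(a_i)$, since $\theta_m$ is $1$-Lipschitz. Hence $\|c_i-\theta(a_i)\|\leq\eta_N$. Also $|\theta_n(p_0)-\theta_n(a_0)|\leq\eta_N$. If $\lambda$ is a Lipschitz constant for $\Phi_j$, we obtain
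$$\bigl\|\theta(a_0)-\Phi_j(\theta(a_1),\dots,\theta(a_k))\bigr\|\geq\delta/2-(1+\lambda)\eta_N.$$
As $\delta\geq\min_i\|a_0-a_i\|-\eta_N$, letting $N\to\infty$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{embed}]
For each $k\geq1$, each rational polynomial $R$ in $k$ variables, and each choice of $g_1,\dots,g_k\in G_0$, define $\Phi:Q^k\to\ell^\infty$ by
$$\Phi(b_1,\dots,b_k)=\mu\Bigl(x\mapsto R\bigl(f_{b_1}(xg_1),\dots,f_{b_k}(xg_k)\bigr)\Bigr).$$
This map is Lipschitz by Theorem \ref{key}(2). Since the orbit of $x_0$ is dense,
$$\Phi(b_1,\dots,b_k)(n)=\inf_{h\in G}\,\max_{g\in F_n}R\bigl(f_{b_1}(x_0hgg_1),\dots,f_{b_k}(x_0hgg_k)\bigr),$$
which is upper semicontinuous by Theorem \ref{key}(3). Let $\theta$ be given by Lemma \ref{free} for this countable family of maps.

Let $\mathcal{A}_C$ be the closed, $G$-invariant, unital subalgebra of $C(M)$ generated by $\{f_{\theta(a)}:a\in C\}$, and let $X_C$ be the corresponding factor of $M$. The map $a\mapsto f_{\theta(a)}$ is $1$-Lipschitz, so any norm-dense subset of $C$ gives the same algebra. In particular, $X_C$ is metrizable when $C$ is separable.

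If $C'\subseteq C$, then $\mathcal{A}_{C'}\subseteq\mathcal{A}_C$, so $X_{C'}$ is a factor of $X_C$. Conversely, suppose $X_{C'}$ is a factor of $X_C$, and let $a\in C'$. Then
$$\theta(a)=\mu(f_{\theta(a)})\in I(X_{C'})\subseteq I(X_C)=\mu(\mathcal{A}_C).$$
The rational polynomials in the $G_0$-translates of the generators are dense in $\mathcal{A}_C$. So for each $\epsilon>0$, the point $\theta(a)$ is within $\epsilon$ of some $\Phi(\theta(a_1),\dots,\theta(a_k))$ with $a_1,\dots,a_k\in C$. By the choice of $\theta$, the point $a$ is within $2\epsilon$ of $C$. Hence $a\in C$.

Finally, for $s\in Q^{\N}$, define $\xi_s\in\mathbb{H}$ by $\xi_s(k,h)=f_{\theta(s_k)}(x_0h)$, and let $X(s)=\overline{\xi_s\cdot G_0}$. This is the image of $M$ under $x\mapsto(f_{\theta(s_k)}(xh))_{k,h}$. So $X(s)$ belongs to $\Min(G)$ and is isomorphic to $X_C$, where $C$ is the norm closure of $\{s_k:k\in\N\}$. Thus $s\ecl t$ iff $X(s)\cong_GX(t)$. As $s\mapsto\xi_s$ is continuous, the set of $s$ for which $X(s)$ meets a given open set is open. Hence $s\mapsto X(s)$ is Borel.
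\end{proof}

\section{Upper Bounds}

We now give complete invariants for $\cong_G$ in two situations. Part (1) below is due to [MNT], in combination with [BMT]. We prove it here because the same argument gives both parts and works directly with our coding of flows.

\begin{prop}\label{upper}
\mbox{}
\begin{enumerate}
\item If $M$ is metrizable, then $\cong_G$ is smooth.
\item If $\Gamma$ is trivial, then $\cong_G$ is Borel reducible to $\ecl$.
\end{enumerate}
\end{prop}

\begin{proof}
In both cases $\Gamma$ is a compact metrizable group under uniform convergence; in case (1) this follows from Corollary \ref{weight} and Proposition \ref{star}. Let $L=\prod_k[0,2^{-k}]$ with the supremum norm, and fix a countable dense $L_0\subseteq L$. Let $J$ be the countable set of functions $p:F\to L_0$ with $F\subseteq G_0$. For a minimal flow $X$ and $f\in C(X,L)$, define $\tau(f)\in[0,1]^J\cong Q$ by
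$$\tau(f)(p)=\min_{x\in X}\ \max_{g\in\mathrm{dom}(p)}\|f(xg)-p(g)\|.$$
Like $\mu$, the map $\tau$ is $1$-Lipschitz and is unchanged by pulling back along factor maps. Let $T(X)$ be the norm closure of $\tau(C(X,L))$. This depends only on the isomorphism type of $X$.

\begin{claim}
If $f,f'\in C(M,L)$ and $r=\|\tau(f)-\tau(f')\|$, then $\|f\circ\gamma-f'\|\leq r$ for some $\gamma\in\Gamma$.

To see this, fix $y\in M$. Given $F\subseteq G_0$ and $\epsilon>0$, pick $p:F\to L_0$ within $\epsilon$ of $g\mapsto f'(yg)$. Then $\tau(f)(p)\leq r+\epsilon$, so there is $x$ with $\|f(xg)-f'(yg)\|\leq r+2\epsilon$ for all $g\in F$. By compactness, some $x$ satisfies $\|f(xg)-f'(yg)\|\leq r$ for all $g\in G_0$, and hence for all $g\in G$. By Lemma \ref{graph}, the orbit closure of $(y,x)$ contains the graph of some $\gamma\in\Gamma$, which is as required.
\end{claim}

Suppose $X,Y\in\Min(G)$ and $T(X)=T(Y)$. Fix factor maps from $M$ onto $X$ and $Y$, and use them to view functions on $X$ and $Y$ as functions on $M$. Pick an injective $f\in C(X,L)$. By the claim, there are $f_i\in C(Y,L)$ and $\gamma_i\in\Gamma$ with $\|f\circ\gamma_i-f_i\|\to0$. We may assume $\gamma_i\to\gamma$, and then $f\circ\gamma\in C(Y,L)$. The coordinates of $f$ generate $C(X)$, so $C(X)\circ\gamma\subseteq C(Y)$. Likewise $C(Y)\circ\gamma'\subseteq C(X)$ for some $\gamma'\in\Gamma$. With $\sigma=\gamma\circ\gamma'$, we have
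$$C(X)\circ\sigma\subseteq C(Y)\circ\gamma'\subseteq C(X).$$
In a compact group, $\sigma^{-1}$ is a limit of positive powers of $\sigma$, so also $C(X)\circ\sigma^{-1}\subseteq C(X)$. Both inclusions above are therefore equalities, and $X\cong_GY$.

Now let $(u_i)$ be dense in $C(\mathbb{H},L)$. By the Tietze extension theorem, $T(X)$ is the norm closure of $\{\tau(u_i|_X):i\in\N\}$. The map $X\mapsto(\tau(u_i|_X))_i$ is continuous from $\Min(G)$ to $Q^{\N}$, and we have shown that it reduces $\cong_G$ to $\ecl$. If $M$ is metrizable, then every $T(X)$ is a closed subset of the norm-separable set $T(M)$. Taking $(t_j)$ dense in $T(M)$, the sequence of real numbers $(\inf_i\|t_j-\tau(u_i|_X)\|)_j$ is a Borel complete invariant for $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $G$ be the kaleidoscopic group associated to the action of $\mathbb{Z}$ on itself by translations. This is a non-Archimedean Polish group, so is isomorphic to a closed subgroup of $S_\infty$. Basso and Tsankov show that $M(G)$ is not metrizable and that it coincides with the Furstenberg boundary of $G$ ([BT], Corollary 1.5 and Theorem 1.6, applied with trivial point stabilizer). In particular, $M(G)$ is proximal, meaning that every subflow of $M\times M$ meets the diagonal. Applying this to the graph of $\gamma\in\Gamma$, we see that $\gamma$ has a fixed point, so is the identity by minimality. The two reductions now come from Theorem \ref{embed} and Proposition \ref{upper}(2).
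\end{proof}

\section{Ramsey Degrees}

In this section, $\mathbf{K}$ is a \fr structure with age $\mathcal{K}$, and $G=\aut{\mathbf{K}}$. Fix $\mathbf{A}\in\mathcal{K}$, and write $H=\emb{\mathbf{A},\mathbf{K}}$ for the set of embeddings of $\mathbf{A}$ into $\mathbf{K}$. The \emph{Ramsey degree} of $\mathbf{A}$ is the least $k$, if there is one, such that for every finite coloring of $H$ and every $\mathbf{B}\in\mathcal{K}$, there is $e\in\emb{\mathbf{B},\mathbf{K}}$ for which $e\circ\emb{\mathbf{A},\mathbf{B}}$ receives at most $k$ colors.

The $k$-colorings of $H$ form a $G$-flow under $(\chi\cdot g)(e)=\chi(g\circ e)$. We identify the flow $2^H$ of $2$-colorings with the space of subsets of $H$. A $k$-coloring is \emph{syndetic} if there is a finite $H_0\subseteq H$ such that all $k$ colors appear on $g\circ H_0$ for every $g\in G$. By [Z1], Proposition 4.8, the Ramsey degree of $\mathbf{A}$ is at least $k$ iff $H$ has a syndetic $k$-coloring.

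\begin{theorem}\label{local}
If $\mathbf{A}$ has Ramsey degree $k<\infty$, then $2^H$ has at least $k+1$ and at most $2^k$ minimal subflows. If $\mathbf{A}$ has infinite Ramsey degree, then $2^H$ has $\cc$ pairwise non-isomorphic minimal subflows.
\end{theorem}

\begin{proof}
Fix $e\in H$, and let $V=\{g\in G:g\circ e=e\}$, an open subgroup. Let $\mathcal{B}$ be the Boolean algebra of $V$-invariant clopen subsets of $M$. Since $G$ acts transitively on $H$, the $G$-maps $M\to2^H$ are exactly the maps
$$\pi_P(x)=\{g\circ e:xg\in P\},\qquad P\in\mathcal{B}.$$
So the minimal subflows of $2^H$ are exactly the sets $\pi_P(M)$.

\begin{claim}
If $P\subsetneq P'$ are in $\mathcal{B}$, then $\pi_P(M)\neq\pi_{P'}(M)$.

Indeed, $P$ is $F$-thick iff some member of $\pi_P(M)$ contains $F\circ e$. So if the two subflows were equal, Proposition \ref{dual} would give $\gamma\in\Gamma$ with $\gamma(P')\subseteq P$. The sets $\gamma^n(P'\setminus P)$, for $n\in\N$, would then be pairwise disjoint. But they are all $F$-syndetic for the same $F$, and at most $|F|$ disjoint sets can be $F$-syndetic. This proves the claim.
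\end{claim}

Next, $H$ has a syndetic $k$-coloring iff $M$ can be partitioned into $k$ non-empty members of $\mathcal{B}$. Given such a partition $P_1,\dots,P_k$, choose $F$ so that every $P_i$ is $F$-syndetic. For any $x\in M$, the sets $\pi_{P_i}(x)$ are the color classes of a syndetic coloring, with $H_0=F\circ e$. Conversely, if $\chi$ is a syndetic $k$-coloring, then every coloring in $\overline{\chi\cdot G}$ uses all $k$ colors. Take a $G$-map $\pi:M\to\overline{\chi\cdot G}$, and partition $M$ according to the color $\pi(x)(e)$.

If the Ramsey degree is $k<\infty$, it follows that $\mathcal{B}$ has exactly $2^k$ elements and contains a chain with $k+1$ elements. With the claim, this gives both bounds.

If the Ramsey degree is infinite, then so is $\mathcal{B}$, and we can find pairwise disjoint non-empty sets $P_q\in\mathcal{B}$ indexed by $q\in\mathbb{Q}$. For $t\in\mathbb{R}$, let $Z_t=\bigcup_{q<t}P_q$. As $Z_t$ is invariant under the open subgroup $V$, its indicator function is Lipschitz. Lemma \ref{reg} gives a continuous function which is $1$ on $Z_t$ and $0$ outside $\overline{Z_t}$, so $\overline{Z_t}\in\mathcal{B}$. These sets strictly increase with $t$, so the claim gives $\cc$ distinct minimal subflows. Finally, a $G$-map from a subflow $X\subseteq2^H$ into $2^H$ is determined by one clopen subset of $X$. Hence each isomorphism class contains only countably many of these subflows.
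\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose (1) holds. Then $M$ witnesses (2). Every minimal flow is isomorphic to a member of $\Min(G)$, so there are at most $\cc$ of them, giving (6). Proposition \ref{upper} gives (3). The implication $(3\Rightarrow4)$ is immediate, and $(4\Rightarrow5)$ is Proposition \ref{turb}.

Suppose (1) fails. Then (2) fails by Corollary \ref{weight}, and (5) fails by Theorem \ref{embed}. Every subset of $\{0,1\}^{\N}$ is norm-closed, so Theorem \ref{embed} also gives $2^{\cc}$ pairwise non-isomorphic minimal flows, and (6) fails.

For $G=\aut{\mathbf{K}}$, the equivalence $(1\Leftrightarrow7)$ is Theorem 1.1, and $(7\Leftrightarrow8)$ follows from Theorem \ref{local}.
\end{proof}

\section{Conclusion}

Theorems \ref{main} and \ref{sharp} identify the first jump in the complexity of $\cong_G$. It occurs exactly where $M(G)$ stops being metrizable, and it goes directly from the smooth relations to $\ecl$. At the other extreme, [Min] shows that $\cong_{\mathbb{Z}}$ is as complicated as any orbit equivalence relation, and in particular is not Borel. We have not determined what happens in between. The group used for Theorem \ref{sharp} has a comeager orbit in its universal minimal flow, which suggests the first of the following two problems.

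\begin{prob}
Is $\cong_G$ Borel whenever $M(G)$ has a comeager orbit?
\end{prob}

\begin{prob}
Which equivalence relations above $\ecl$ are Borel bireducible with $\cong_G$ for some Polish group $G$?
\end{prob}

\end{document}
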